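\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{example}[thm]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
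\newcommand{\ii}{\mathrm{i}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\NN}{\mathbf{N}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\textbf{A nilpotent orbit theorem for nonabelian cohomology}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the flat sections of the nonabelian Gauss--Manin connection near a semistable degeneration of projective varieties of any dimension. Over a sector, every flat section is given by convergent series in complex powers of the parameter and its logarithm, stays in a compact part of the moduli space of logarithmic connections, and approaches a unique orbit of the residue exponentially fast. This solves Simpson's degeneration problem for the Gauss--Manin connection. We also prove that the nonabelian Hodge correspondence matches the bounded subsets of the logarithmic de Rham and Dolbeault spaces.
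\end{abstract}

\tableofcontents

\section{Introduction}

Much of what is known about families of algebraic varieties comes from the behavior of their cohomology near a singular fiber. The Gauss--Manin connection has regular singularities \cite{Del70}, so in a suitable frame its flat sections have the form $H(t)\,t^{N}v$, where $H$ is holomorphic, $H(0)=1$ and $N$ is a constant matrix. To first approximation, a flat section is therefore an orbit of the residue. Schmid's nilpotent orbit theorem \cite{Sch73} says that the Hodge filtration extends in the same frame.

In nonabelian Hodge theory, the cohomology of a smooth projective variety is replaced by the moduli space of local systems of rank $n$, in its Betti, de Rham and Dolbeault forms \cite{Cor88,Sim92,Sim94b}. In a family, the de Rham spaces carry a nonlinear Gauss--Manin connection, whose flat sections are the isomonodromic deformations. In the last section of \cite{Sim97}, Simpson posed the problem of understanding how this connection, and the other structures on nonabelian cohomology, degenerate when the variety does.

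Simpson showed that the connection is regular, in the sense that it extends with a logarithmic pole \cite[\S8]{Sim97}. For a nonlinear equation this alone says little about solutions: the system $ty'=yz$, $tz'=-z$ is solved by $(e^{-1/t},1/t)$. The solutions are best understood for the punctured sphere. Their asymptotics were found by Sato--Miwa--Jimbo and Jimbo under conditions on the monodromy \cite{SMJ79,Jim82}, and the special cases of Painlev\'e VI have been studied one at a time \cite{Guz15}. There are series expansions for generic monodromy in genus zero and one \cite{GL18,DDG23}. In arbitrary genus, Cousin and Heu treated local systems with finite mapping class group orbit \cite{CH21}. Recent work relates isomonodromy to Hodge theory along the smooth fibers \cite{HSYZ26}. We do not know of a result that describes all flat sections near a singular fiber, even for curves of genus two.

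This paper gives such a description, with no hypothesis on the monodromy or on the dimension. Let $f:X\to S$ be a \emph{semistable degeneration}: a projective morphism with connected fibers from a smooth complex variety to a smooth curve, which is smooth away from a point $0\in S$, and whose fiber $X_0=\bigcup D_i$ is a reduced simple normal crossings divisor. Put $\Omega=\Omega^1_X(\log X_0)/f^*\Omega^1_S(\log 0)$, and let $\cT$ be the dual vector bundle.

\begin{defn}[Logarithmic moduli spaces]\label{D:moduli}
For $\lambda\in\{0,1\}$, a \emph{$\lambda$-connection} on a fiber of $f$ is a coherent sheaf $E$ with a map $\nabla:E\to E\otimes\Omega$ such that $\nabla(ae)=a\nabla e+\lambda e\otimes da$ and $\nabla^2=0$. We let $M_\lambda\to S$ be Simpson's moduli space of $\lambda$-connections that are
\begin{enumerate}[(a)]
\item pure, with the Hilbert polynomial of $\cO^{\oplus n}$, and
\item Gieseker semistable with respect to $\nabla$-stable subsheaves.
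\end{enumerate}
We write $M_{\dR}=M_1$ and $M_{\Dol}=M_0$, and we fix a locally closed embedding $M_{\dR}\subset\bP^K\times S$.
\end{defn}

Let $t$ be a coordinate at $0$. The Gauss--Manin connection is a vector field $\vv$ on $M_{\dR}$ lifting $t\partial_t$ (Lemma~\ref{L:vector_field}). Its \emph{residue} $\NN$ is its restriction to the fiber $M_{\dR,0}$ over $0$.

Write $t=e^{2\pi\ii\tau}$, with $\tau$ in the upper half plane $\bH$. A local system of rank $n$ on one nearby fiber extends uniquely to a local system $\bL$ on $X\times_S\bH$, and so defines a \emph{flat section} $s:\bH\to M_{\dR}$. Near a point of $D_i\cap D_j$ the nearby fiber contains a vanishing circle, which winds once around $D_i$ and once backwards around $D_j$. The eigenvalues of the monodromy of $\bL$ along these circles are its \emph{local eigenvalues}. They can be arbitrary nonzero complex numbers.

\begin{defn}[Nilpotent orbits]\label{D:orbit}
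Let $\cP$ be the ring of finite sums $\sum p_k(\tau)e^{y_k\tau}$, where the $p_k$ are polynomials and the $y_k$ are real. A \emph{nilpotent orbit} is a holomorphic map $s_0:\bC\to\bP^K\times\{0\}$ with homogeneous coordinates in $\cP$ which, away from a discrete set, takes values in $M_{\dR,0}$ and satisfies $ds_0/d\tau=2\pi\ii\,\NN(s_0)$.
\end{defn}

A \emph{strip} is a set $\{|\re\tau|\le a,\ \im\tau\ge b\}$ with $a,b>0$. It corresponds to a sector in the $t$-plane.

\begin{thm}\label{T:main}
Let $s$ be the flat section attached to any local system $\bL$.
\begin{enumerate}[(1)]
\item There are convergent power series $G_0,\dots,G_K$ in finitely many functions $\tau^ke^{2\pi\ii\beta\tau}$ such that $s=[G_0:\dots:G_K]$ in every strip for $\im\tau\gg0$. Here $k\geq0$, $\re\beta>0$, and $e^{2\pi\ii\beta}$ is either $1$ or a local eigenvalue.
\item The image of every strip under $s$ is relatively compact in $M_{\dR}$.
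\item There is a unique nilpotent orbit $s_0$ such that, for some $\epsilon>0$,
\[
\dist\big(s(\tau),s_0(\tau)\big)=O(|t|^{\epsilon})\qquad\text{in every strip.}
\]
\item If the local eigenvalues have absolute value $1$, then $s_0$ is a rational function of $\tau$, and in every strip $s$ converges to a zero of $\NN$.
\end{enumerate}
\end{thm}

\begin{example}
On the Tate curve $\bC^*/t^{\bZ}$, the line bundle underlying a flat section of rank one is a point $bt^{\beta}\in\bC^*/t^{\bZ}$. If $\beta\ne0$ is purely imaginary, this point circles forever as $t\to0$ along a ray. So a flat section need not have a limit, and the real frequencies in Definition~\ref{D:orbit} are necessary.
\end{example}

We deduce a bound on the number of poles of a flat section (Corollary~\ref{C:poles}). Theorem~\ref{T:open} extends the result to irreducible local systems on open varieties, which includes the collision of two poles in a nonresonant Schlesinger system.

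\bigskip

The second half of the paper concerns the harmonic metric. Fix a Hermitian metric on $\cT$. It induces a metric on each smooth fiber $X_t$, in which the vanishing circles have length comparable to $1$ and the diameter is $O(1+\log|t|^{-1})$. We call a Hermitian metric $h$ on a local system over $X_t$ \emph{$C$-Lipschitz} if $\log\|v\|_h$ is a $C$-Lipschitz function for every nonzero local flat section $v$.

\begin{thm}\label{T:bounded}
Let $\Sigma$ be a set of pairs $(t,L)$, where $0<|t|<1$ and $L$ is a semisimple local system of rank $n$ on $X_t$. The following are equivalent:
\begin{enumerate}[(1)]
\item the associated flat bundles form a relatively compact subset of $M_{\dR}$;
\item the associated Higgs bundles form a relatively compact subset of $M_{\Dol}$;
\item for some $C$, every $L$ in $\Sigma$ has a $C$-Lipschitz metric;
\item for some $C$, the harmonic metric of every $L$ in $\Sigma$ is $C$-Lipschitz.
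\end{enumerate}
\end{thm}

Along a flat section we can also identify the limit of the spectral variety. Put $D_i^\circ=D_i\setminus\bigcup_{j\ne i}D_j$. Since $f$ is smooth along $D_i^\circ$, the local system $\bL$ induces a local system $\bL_i$ on $D_i^\circ$.

\begin{thm}\label{T:limit}
Let $\bL$ be semisimple, and let $\theta_\tau$ be its Higgs field on the fiber over $\tau$. As $\im\tau\to\infty$ in a strip, $\tr(\theta_\tau^k)$ converges to a section of $\Sym^k\Omega$ over $X_0$. Over $D_i^\circ$ the limit is $\tr(\theta_i^k)$, where $\theta_i$ is the Higgs field of the tame pure imaginary harmonic metric on the semisimplification of $\bL_i$.
\end{thm}

For curves, convergence results of this kind were proved by Wolf for hyperbolic structures \cite{Wol91} and by Loftin for convex projective structures \cite{Lof04}, and Swoboda gave a gluing construction in rank two \cite{Swo17}. Simpson's problem also asks about the quaternionic structure. Theorems~\ref{T:bounded} and~\ref{T:limit} address that part only partially, since we do not determine the asymptotics of the hyperk\"ahler metric.

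The proof of Theorem~\ref{T:main} does not use the nonlinear equations to construct solutions. We write $\bL$ in Deligne's frames near each component of $X_0$. Frames on different components differ by matrices $t^B$, as in the genus zero constructions of \cite{Jim82,GL18}. We treat the entries of these matrices as coordinates on an analytic space, so that the transcendental family becomes an arc in a finite dimensional holomorphic family. That family can be algebraized, and Langton's theorem then controls all of its limits at once.

\subsection*{Notation and conventions}
We shrink $S$ whenever convenient. We assume that $S$ is affine, and that $t$ is an \'etale coordinate which vanishes only at $0$ and identifies a neighborhood of $0$ with a disc of radius greater than $1$. The condition $|t|<1$ refers to this neighborhood. Compactness always refers to the analytic topology, and $\dist$ is taken for a fixed Riemannian metric on $\bP^K\times S$. Frames are row vectors. The letter $C$ denotes a positive constant that is independent of $t$ and may change from line to line.

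\section{Flat sections}

This section proves Theorem~\ref{T:main}. After recalling the moduli spaces, we show in Proposition~\ref{P:gluing} that local systems with gluing matrices of moderate size fit into a finite dimensional family whose classifying map extends to a modification of the base. We then apply this to a flat section.

\subsection{The moduli of logarithmic connections}

A $\lambda$-connection is a module over a sheaf of rings of differential operators on $X/S$ in the sense of \cite[\S2]{Sim94a}. By \cite[Thms.~3.8 and~4.7]{Sim94a}, $M_\lambda$ is quasi-projective over $S$ and universally corepresents the functor of semistable families. It is a good quotient of a quasi-projective scheme $Q_\lambda$ by a reductive group, and the closed orbits correspond to polystable objects. There is a universal object $\cE$ on $X\times_SQ_\lambda$ with a surjection $\cO(-m)^{\oplus r}\to\cE$.

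A flat bundle on a smooth fiber is semistable, because its $\nabla$-stable subsheaves are flat bundles and so have vanishing rational Chern classes. Thus every local system of rank $n$ defines a point of $M_{\dR}$. The next lemma is Simpson's regularity \cite[\S8]{Sim97}. We include the construction because our sheaves need not be locally free.

\begin{lemma}\label{L:vector_field}
There is an algebraic vector field $\vv$ on $M_{\dR}$ lifting $t\partial_t$ such that every flat section satisfies $ds/d\tau=2\pi\ii\,\vv(s)$.
\end{lemma}
\begin{proof}
Work over $\bC[\varepsilon]/(\varepsilon^2)$, and let $\phi$ be the automorphism $1+\varepsilon t\partial_t$ of $S$. Locally on $X$, lift $t\partial_t$ to a vector field tangent to $X_0$. This gives a local automorphism of $X$ over $\phi$ that preserves $\Omega$, along which we can pull back a family of connections.

Two lifts differ by a section $\xi$ of $\cT$, and $1+\varepsilon\nabla_\xi$ identifies the two pullbacks. It respects the connections because $\nabla$ is integrable, and it satisfies the cocycle condition because $\nabla_\xi$ is additive in $\xi$. We obtain an automorphism of the moduli functor over $\phi$ which is the identity modulo $\varepsilon$. It induces such an automorphism of $M_{\dR}$, that is, a vector field $\vv$.

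The relative connection on $\bL\otimes\cO$ extends to an absolute flat connection. This identifies the first order variation of the family in $\tau$ with the pullback just constructed, which gives the differential equation.
\end{proof}

\begin{lemma}\label{L:langton}
Let $A$ be a discrete valuation ring over $S$ in which $t\neq0$, and let $E$ be a semistable $\lambda$-connection on the generic fiber of $X_A$ with the Hilbert polynomial of $\cO^{\oplus n}$. If $E$ extends to a coherent $\lambda$-connection on $X_A$, then its moduli point extends to $\Spec A\to M_\lambda$.
\end{lemma}
\begin{proof}
The scheme $X_A$ is normal. The reflexive hull of the extension is again a $\lambda$-connection, it is flat over $A$, and its special fiber is pure. Langton's theorem for modules over a Lie algebroid \cite[Thm.~5.3]{Lan14} says that such a family has a submodule with the same generic fiber and a Gieseker semistable special fiber.
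\end{proof}

\subsection{Gluing local systems}

\subsubsection*{Charts and frames}

A \emph{chart} is a polydisc $V\subset X$ centered at a point of $X_0$, with coordinates $(x_i)_{i\in I(V)}$ and $z=(z_1,z_2,\dots)$ defined near its closure, such that $t=\prod_{i\in I(V)}x_i$ and $D_i\cap V=\{x_i=0\}$. The universal cover $\widetilde V$ of $V\setminus X_0$ has coordinates $\xi_i=\log x_i$ and $z$. We let $\widetilde V_\tau\subset\widetilde V$ be the convex set where $\sum\xi_i=2\pi\ii\tau$. For $\im\tau\gg0$ it is the universal cover of $V\cap X_t$. Let $\gamma_{ij}$ be the deck transformation that adds $2\pi\ii$ to $\xi_j$ and subtracts $2\pi\ii$ from $\xi_i$.

Choose finitely many charts $V_\alpha$ and open sets $U_\alpha\Subset V_\alpha$ that cover $X_0$. Enlarge $\{V_\alpha\}$ to a finite set of charts $\cV$ such that each point of $\overline U_\alpha\cap\overline U_\beta\cap X_0$ lies in a member of $\cV$ contained in $V_\alpha\cap V_\beta$. For each inclusion $V\subset V'$ in $\cV$, fix a lift $\widetilde V\to\widetilde V'$ that preserves $\tau$.

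\begin{notn}\label{N:frames}
Let $L$ be a local system on $X_t$, with $t=e^{2\pi\ii\tau}$. A \emph{framing} of $L$ is a choice of a basis $e_{V,i}$ of flat sections over $\widetilde V_\tau$ for each $V\in\cV$ and each $i\in I(V)$. It determines matrices in $\GL_n(\bC)$ by
\[
\gamma_{ij}^*e_{V,i}=e_{V,i}M_{V,i,j},\qquad e_{V,k}=e_{V,i}\,b_{V,i,k},\qquad e_{V,i}=e_{V',i}\,c_{V,V',i}\quad(V\subset V').
\]
Let $\ell$ be a holomorphic function near the eigenvalues of all the $M_{V,i,j}$ with $e^{-2\pi\ii\ell(\mu)}=\mu$ and $\ell(1)=0$. Put
\[
B_{V,i,j}=\ell(M_{V,i,j}),\qquad F_{V,i}=e_{V,i}\exp\Big(\sum_j\xi_jB_{V,i,j}\Big),\qquad g_{V,i,k}=e^{-2\pi\ii\tau B_{V,i,k}}\,b_{V,i,k}.
\]
\end{notn}

For fixed $V$ and $i$ the matrices $M_{V,i,j}$ commute. Hence $F_{V,i}$ is invariant under deck transformations, and it is a frame of $L\otimes\cO$ on $V\cap X_t$.

\begin{lemma}\label{L:transition}
These frames satisfy
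\begin{align}
\nabla F_{V,i}&=F_{V,i}\sum_jB_{V,i,j}\frac{dx_j}{x_j},\label{E:connection}\\
F_{V,k}&=F_{V,i}\Big(\prod_jx_j^{K_j}\Big)g_{V,i,k},\label{E:branches}\\
F_{V,i}&=F_{V',i}\exp\Big(\sum_{j\in I(V')}\varphi_jB_{V',i,j}\Big)c_{V,V',i}.\label{E:charts}
\end{align}
Here $K_j=\ell(M_{V,i,j}M_{V,i,k}^{-1})-B_{V,i,j}+B_{V,i,k}$ is diagonalizable with integer eigenvalues, and the $\varphi_j$ are holomorphic functions on $V$ that depend only on the charts.
\end{lemma}
\begin{proof}
The first formula holds because $e_{V,i}$ is flat. For the second, drop $V$ from the notation. Since $\gamma_{kj}=\gamma_{ij}\gamma_{ik}^{-1}$, we have
\[
b_{i,k}M_{k,j}b_{i,k}^{-1}=M_{i,j}M_{i,k}^{-1},\qquad\text{so}\qquad b_{i,k}B_{k,j}b_{i,k}^{-1}=B_{i,j}-B_{i,k}+K_j.
\]
The three terms on the right commute, and $e^{2\pi\ii K_j}=1$. Substituting into the definition of $F_k$ and using $\sum\xi_j=2\pi\ii\tau$ gives \eqref{E:branches}.

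Finally, $c_{V,V',i}$ conjugates $B_{V,i,j}$ to $B_{V',i,j}$ for $j\in I(V)$. This gives \eqref{E:charts} with $\varphi_j=\xi_j-\xi'_j$ for $j\in I(V)$ and $\varphi_j=-\xi_j'$ otherwise. Each $\varphi_j$ is a logarithm of a unit on the polydisc $V$.
\end{proof}

\subsubsection*{A finite dimensional family}

\begin{defn}\label{D:moderate}
Let $\Sigma$ be a set of framed local systems $(\tau,L,e)$, with $\tau$ in a strip and $\im\tau$ unbounded. We say that $\Sigma$ is \emph{moderate} if, as $\im\tau\to\infty$ in $\Sigma$,
\begin{enumerate}[(a)]
\item the matrices $M_{V,i,j}$ and $c_{V,V',i}$ converge in $\GL_n(\bC)$, and
\item $\|b_{V,i,k}^{\pm1}\|=O(|t|^{-C})$ for some $C$.
\end{enumerate}
\end{defn}

For a moderate set we use a single function $\ell$, defined near the eigenvalues of the limits in (a). The matrices $B_{V,i,j}$ are then bounded, so $t^\nu g_{V,i,k}^{\pm1}\to0$ for a large integer $\nu$. The point
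\begin{equation}\label{E:coordinates}
w(\tau,L,e)=\big(t,\ M_{V,i,j},\ c_{V,V',i},\ t^\nu g_{V,i,k},\ t^\nu g_{V,i,k}^{-1}\big)
\end{equation}
therefore converges to a point $w_0$ of a fixed affine space. Let $W$ be the smallest reduced analytic germ at $w_0$ that contains these points for $\im\tau\gg0$.

\begin{prop}\label{P:gluing}
Let $\Sigma$ be moderate. There are a projective bimeromorphic morphism $W'\to W$, which is an isomorphism where $t\neq0$, and a holomorphic map $\Phi:W'\to M_{\dR}$ such that $\Phi(w(\tau,L,e))$ is the moduli point of $L$ for all members of $\Sigma$ with $\im\tau\gg0$. In particular, these moduli points form a relatively compact set.
\end{prop}
\begin{proof}
Put $R=\cO_{W,w_0}$ and $X_W=X\times_SW$. Since $t$ does not vanish on $\Sigma$, it is a nonzerodivisor in $R$. We shrink $W$ freely. There are three steps.

\medskip
\textbf{Step 1.} We construct a meromorphic connection on $X_W$. Using the relation $\prod x_i=t$, a holomorphic function on $X_W$ near a point of the fiber over $w_0$ can be written, in a chart centered at that point, as
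\begin{equation}\label{E:expansion}
\sum_{a,a'}q_{a,a'}(w)\,x^az^{a'},\qquad\text{where }\min_ia_i=0.
\end{equation}
The monomials $x^a$ that occur are distinct characters of the torus acting on a fiber with $t\ne0$. So if the function vanishes on the fibers over the points \eqref{E:coordinates}, then all $q_{a,a'}$ vanish at those points, and the function is zero by the definition of $W$. Thus an identity between sections of $\cO[1/t]$ can be checked on the members of $\Sigma$.

The coefficients in \eqref{E:connection}--\eqref{E:charts} make sense on $X_W$. Indeed, $B_{V,i,j}$ is a holomorphic function of $w$. So is $K_j$, because $M_{V,i,j}M_{V,i,k}^{-1}$ and $M_{V,k,j}$ have the same characteristic polynomial. We interpret $x_j^{K_j}$ as the finite sum $\sum_mx_j^mp_m(K_j)$, where the $p_m$ are the Lagrange polynomials for the eigenvalues of $K_j(w_0)$. Each $x_j$ divides $t$, and $g_{V,i,k}^{\pm1}$ has entries in $t^{-\nu}R$. Hence the matrix in \eqref{E:branches} lies in $\GL_n(\cO[1/t])$, and the matrix in \eqref{E:charts} lies in $\GL_n(\cO)$.

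Over $U_\alpha$, take the free $\cO[1/t]$-module with bases $F_{V_\alpha,i}$ related by \eqref{E:branches}, and with the connection \eqref{E:connection}. Near a point of $U_\alpha\cap U_\beta$, glue these modules by \eqref{E:charts}, using a chart $V\subset V_\alpha\cap V_\beta$. Independence of choices, the cocycle condition, compatibility with the connections and integrability all hold on the members of $\Sigma$ by Lemma~\ref{L:transition}. They therefore hold near the fiber over $w_0$. Since that fiber is compact, we obtain a locally free $\cO[1/t]$-module $\cM$ on $X_W$ with an integrable relative connection. Its fiber over $w(\tau,L,e)$ is $L\otimes\cO$.

\medskip
\textbf{Step 2.} We find a coherent $\nabla$-stable lattice in $\cM$. In a chart $V$, let $\cF_i$ be the $\cO$-span of $F_{V,i}$ and put $y_i=\prod_{j\ne i}x_j$. Let $\cE\subset\cM$ consist of the sections that lie in $\cF_i$ over $\{y_i\ne0\}$ for every $i$. This is a condition only at points lying over $\bigcup D_i^\circ$, and by \eqref{E:charts} it does not depend on the chart. By \eqref{E:connection} the sheaf $\cE$ is $\nabla$-stable.

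To prove coherence, fix $k\in I(V)$ and choose $m$ with $t^m\cF_i\subset\cF_j$ for all $i,j$. We claim that
\[
t^m\cF_k\subset\cE\subset t^{-m}\cF_k.
\]
The first inclusion is clear. The second holds over $\bigcup_i\{y_i\ne0\}$, so it suffices to show that a section of $\cO/t^r$ vanishing on this open set is zero. Write the section in the form \eqref{E:expansion}. On $\{y_i\neq0\}$ we have $x^a=t^{a_i}\prod_{j\ne i}x_j^{a_j-a_i}$, and these Laurent monomials are distinct. Thus $q_{a,a'}=0$ modulo $t^r$ whenever $a_i=0$. Every $a$ has a zero entry, which proves the claim.

It follows that $\cE$ is the intersection over $i$ of the preimages in $t^{-m}\cF_k$ of the $y_i$-power torsion of $t^{-m}\cF_k/\cF_i$. So $\cE$ is coherent, and $\cE[1/t]=\cM$.

\medskip
\textbf{Step 3.} By relative GAGA \cite[Ch.~VIII]{Hak72}, coherent sheaves on the germ of $X_W$ along the fiber over $w_0$ are equivalent to coherent sheaves on the projective $R$-scheme $X_R$. A connection is an $\cO$-linear splitting of the first jet sequence, so $(\cE,\nabla)$ is algebraic. Over $R[1/t]$ it is a family of flat bundles on smooth fibers, and it defines a morphism $\Spec R[1/t]\to M_{\dR}$.

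Let $Z\subset\bP^K_R$ be the closure of the graph of this morphism. Every point of $Z$ with $t=0$ is the image of the closed point under a map $\Spec A\to Z$, where $A$ is a discrete valuation ring in which $t\ne0$. The pullback of $\cE$ to $X_A$ is a coherent connection extending its generic fiber. By Lemma~\ref{L:langton} and the separatedness of $\bP^K$, the given point maps into $M_{\dR}$. As $Z$ is reduced, the map $Z\to\bP^K\times S$ factors through $M_{\dR}$. We take $W'$ to be the analytic space over $W$ defined by $Z$. The last assertion follows because $W'\to W$ is proper.
\end{proof}

\subsection{The proof of Theorem~\ref{T:main}}

We first record the properties of $\cP$ that we need. Write $\|P\|_{\tau,r}$ for the maximum of $|P|$ on the closed disc of radius $r$ about $\tau$.

\begin{lemma}\label{L:exponential}
Let $0\neq P\in\cP$. There is an integer $d$ such that in every strip, and for every fixed $r\geq1$,
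\[
C^{-1}|\tau|^{-d}\le\|P\|_{\tau,1}\le C|\tau|^d\qquad\text{and}\qquad\|P\|_{\tau,r}\le C\|P\|_{\tau,1}.
\]
In particular, an element of $\cP$ that is $O(|t|^\epsilon)$ in every strip, for some $\epsilon>0$, is zero.
\end{lemma}
\begin{proof}
The translates of $P$ span a finite dimensional space, on which all norms are equivalent. The operator $d/d\tau$ has real eigenvalues on this space. So for $\tau$ in a strip, translation by $\pm\tau$ has norm $O(|\tau|^d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
(1) and (2). The pullback of $\bL$ to each $\widetilde V$ is trivial. Choose the bases $e_{V,i}$ over all of $\widetilde V$. Then the matrices $M$, $b$ and $c$ of Notation~\ref{N:frames} do not depend on $\tau$, so the fibers of $\bL$ over a strip form a moderate set. Proposition~\ref{P:gluing} gives (2).

The nonconstant coordinates in \eqref{E:coordinates} are $t$ and the entries of $t^\nu g^{\pm1}_{V,i,k}$. For large $\nu$ they are linear combinations of functions $\tau^ke^{2\pi\ii\beta\tau}$ of the kind described in (1). The ring $R$ is a domain, since it embeds in the ring of germs of holomorphic functions at the top of the strip. Hence the rational map $\Phi$ has homogeneous coordinates $G_0,\dots,G_K\in R$. This proves (1) in one strip. The same series converge far enough up any other strip, and the identity persists by analytic continuation.

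\medskip
\noindent(3). Write $e^{2\pi\ii\beta\tau}=t^{\re\beta}e^{-2\pi(\im\beta)\tau}$, and group the terms of the absolutely convergent series $G_i$ according to the real power of $t$. This gives $G_i=\sum_ct^cP_{i,c}$, where $P_{i,c}\in\cP$ and $c$ runs over a closed discrete subset of $\bR_{\ge0}$. Divide all the $G_i$ by the lowest power of $t$ that occurs. Then for some $\delta>0$,
\begin{equation}\label{E:leading}
G_i=P_i+O(|t|^\delta)\qquad\text{in every strip,}
\end{equation}
where the $P_i\in\cP$ are not all zero. By Cauchy's estimates the same holds for derivatives. Put $s_0=([P_0:\dots:P_K],0)$, and fix $0<\epsilon<\min(\delta,1)$. By Lemma~\ref{L:exponential}, within distance $1$ of each $\tau$ high in a strip there is a point $\tau'$ with $\max_i|P_i(\tau')|\ge C^{-1}|\tau|^{-d}$. At this point
\begin{equation}\label{E:good_point}
\dist(s(\tau'),s_0(\tau'))=O(|t|^\epsilon).
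\end{equation}

We check that $s_0$ is a nilpotent orbit. Let $\overline M$ be the closure of $M_{\dR}$ in $\bP^K\times S$. If a homogeneous polynomial $Q$ with coefficients in $\cO(S)$ vanishes on $\overline M$, then $Q(0;P)$ is exponentially small by \eqref{E:leading}, and so it is zero. Thus $s_0$ lies in $\overline M$. By (2) and \eqref{E:good_point} it meets the open subset $M_{\dR}$, and therefore it leaves $M_{\dR}$ only at a discrete set of points.

Choose a homogeneous polynomial $H$ with $H(0;P)\neq0$ such that $\overline M\cap\{H\ne0\}$ is contained in $M_{\dR}$. For a regular function $\varphi$ on this affine open set we have $(\varphi\circ s)'=2\pi\ii\,(\vv\varphi)\circ s$. After clearing powers of $H$, this is a polynomial identity in the $G_i$ and $G_i'$. The corresponding identity for $s_0$ holds in $\cP$ up to an exponentially small error, so it holds exactly. Hence $ds_0/d\tau=2\pi\ii\,\NN(s_0)$ wherever $s_0$ lies in $M_{\dR}$.

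It remains to pass from $\tau'$ to $\tau$. By (2) there is a compact set in $M_{\dR}$ that contains the image under $s$ of a slightly wider strip. Choose a compact neighborhood $\mathcal K\subset M_{\dR}$ of this set in $\overline M$. On $\mathcal K$, the field $\vv$ is the restriction of a smooth vector field on $\bP^K\times S$, so it is Lipschitz. Both $s$ and $s_0$ are integral curves of $2\pi\ii\,\vv$. By Gr\"onwall's inequality, their distance grows by at most a constant factor along the segment from $\tau'$ to $\tau$, for as long as $s_0$ stays in $\mathcal K$. When $\im\tau\gg0$, this and \eqref{E:good_point} prevent $s_0$ from leaving $\mathcal K$, and the estimate follows.

If $[\widetilde P_0:\dots:\widetilde P_K]$ is another nilpotent orbit with this property, then each $P_i\widetilde P_j-P_j\widetilde P_i$ is exponentially small and hence zero. This proves uniqueness.

\medskip
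\noindent(4). In this case every $\beta$ is real, so the $P_i$ are polynomials. Thus $s_0$ has a limit as $\tau\to\infty$, and its derivative tends to zero. By (2) and (3) the limit lies in $M_{\dR,0}$ and is also the limit of $s$. The differential equation shows that $\NN$ vanishes there.
\end{proof}

\begin{coroll}\label{C:poles}
Let $Z\subset\bP^K\times S$ be an algebraic hypersurface that does not contain the image of $s$. In any strip, the number of points $\tau$ with $s(\tau)\in Z$ and $\im\tau\le T$ is $O(T)$. It is bounded if the local eigenvalues have absolute value $1$.
\end{coroll}
\begin{proof}
Let $Q$ be a homogeneous polynomial that vanishes on $Z$ but not along $s$. As in \eqref{E:leading}, we have $Q(t;G)=t^c(P+O(|t|^\delta))$ with $0\ne P\in\cP$. By Lemma~\ref{L:exponential}, for $\im\tau\gg0$ the maxima of $|t^{-c}Q(t;G)|$ on the discs of radii $1$ and $6$ about $\tau$ are comparable. Jensen's formula then bounds the number of zeros in the smaller disc. In the second case $P$ is a polynomial, and there are no zeros for $\im\tau\gg0$.
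\end{proof}

\subsection{Open varieties}

Let $D\subset X$ be a divisor with no vertical components, such that $X_0+D$ has simple normal crossings and $D$ has relative normal crossings over $S\setminus0$. Let $\bL$ be an irreducible local system on $(X\setminus D)\times_S\bH$. For each component of $D$, choose logarithms of the eigenvalues of the monodromy around it. This determines Deligne's extension of $\bL$ across $D$ \cite{Del70}. Replace $\Omega$ by the sheaf of relative forms with logarithmic poles along $X_0+D$, and define $M_{\dR}$ using the Hilbert polynomial of this extension. Its fibers are stable because $\bL$ is irreducible, so we again obtain a map $s:\bH\to M_{\dR}$.

\begin{thm}\label{T:open}
Theorem~\ref{T:main} and Corollary~\ref{C:poles} hold for this map $s$.
\end{thm}
\begin{proof}
The proofs of Lemmas~\ref{L:vector_field} and~\ref{L:langton} apply, with vector fields tangent to $X_0+D$. Use charts in which $D$ is a union of hyperplanes $\{z_h=0\}$, and let $\widetilde V$ be the universal cover of $V\setminus(X_0\cup D)$. Multiply $F_{V,i}$ by $\prod_hz_h^{B_h}$, where $B_h$ is the chosen residue along $\{z_h=0\}$, written in the basis $e_{V,i}$. The result is a frame of Deligne's extension.

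The $B_h$ are constant, they commute with the $M_{V,i,j}$, and they are intertwined by the matrices $b$ and $c$. So \eqref{E:branches} is unchanged, \eqref{E:connection} gains the terms $B_h\,dz_h/z_h$, and the exponent in \eqref{E:charts} gains terms $\varphi_hB_h$ with $\varphi_h$ a logarithm of a unit. Steps 1 and 2 of Proposition~\ref{P:gluing} go through word for word.

In Step 3, take the graph over the open subset of $\Spec R[1/t]$ where the family is semistable. The map $W'\to W$ is then an isomorphism over an open set that contains the points \eqref{E:coordinates}. This is all that the remaining arguments use.
\end{proof}

\section{Harmonic metrics}

We now compare the de Rham and Dolbeault spaces and prove Theorems~\ref{T:bounded} and~\ref{T:limit}. The main step is Proposition~\ref{P:curves}, which says that on a degenerating curve the existence of one Lipschitz metric bounds the Higgs field.

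\subsection{General analysis of bounded sets}

Let $\cA$ be the vector bundle $\bigoplus_{k=1}^nf_*\Sym^k\Omega$ on $S$. After shrinking $S$, its formation commutes with base change over $S\setminus0$. Its fiber at $0$ injects into $\bigoplus H^0(X_0,\Sym^k\Omega)$, so the supremum over $X_t$ defines a continuous norm on $\cA$. For a Higgs bundle on a smooth fiber, put $\chi(\theta)=(\tr\theta^k)_{k}\in\cA$. Thus $\chi(\theta)$ is bounded if and only if the eigenvalues of $\theta$ are bounded in our metric.

\begin{lemma}\label{L:compact}
In Theorem~\ref{T:bounded}, (1) implies (3), and (2) implies that $\chi(\theta)$ is bounded on $\Sigma$.
\end{lemma}
\begin{proof}
A compact subset of a good quotient is the image of a compact set of points with closed orbits. This follows from the properness of the Kempf--Ness set over an affine quotient \cite{Nee85,Sch89}. So our polystable objects are fibers of the universal object $\cE$ over a compact subset of $Q_\lambda$.

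Locally on $X\times_SQ_\lambda$, the surjection $\cO(-m)^{\oplus r}\to\cE$ gives generators $\sigma_1,\dots,\sigma_r$. For $\xi$ in a local frame of $\cT$ we have $\nabla_\xi\sigma_j=\sum_ka_{jk}\sigma_k$, with holomorphic coefficients $a_{jk}$. By compactness we can use finitely many such presentations, with bounded coefficients.

If $\lambda=0$, the eigenvalues of $\theta(\xi)$ are among those of $(a_{jk})$, so they are bounded. If $\lambda=1$, give each fiber the quotient of a fixed metric on $\cO(-m)^{\oplus r}$. Along a path of unit speed in $X_t$, parallel transport is induced by a linear differential equation on $\bC^r$ with bounded coefficients. So the quotient metrics are uniformly Lipschitz.
\end{proof}

\begin{lemma}\label{L:lipschitz}
In Theorem~\ref{T:bounded}, (3) implies (1).
\end{lemma}
\begin{proof}
We show that every sequence in $\Sigma$ has a subsequence that converges in $M_{\dR}$. If $t$ stays away from $0$, the monodromy of a fixed set of generators is bounded in a suitable basis. The claim then follows because the Riemann--Hilbert correspondence is a homeomorphism in smooth families \cite[\S7]{Sim94b}. So assume that $t\to0$, and choose $\tau$ with $|\re\tau|\le1$.

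On the convex set $\widetilde V_\tau$, our metric is uniformly equivalent to the Euclidean metric in the coordinates $(\xi,z)$. Let $p_{V,i}\in\widetilde V_\tau$ be the point at which $z$ and the $\xi_j$ with $j\neq i$ take fixed values, independent of $\tau$. Choose $e_{V,i}$ to be orthonormal at $p_{V,i}$ for the given Lipschitz metric.

The distances from $p_{V,i}$ to $\gamma_{ij}p_{V,i}$ and to $p_{V',i}$ are bounded, and its distance to $p_{V,k}$ is $O(\log|t|^{-1})$. Hence the matrices $M^{\pm1}$ and $c^{\pm1}$ are bounded, and $\|b^{\pm1}\|=O(|t|^{-C})$. A subsequence is therefore moderate, and Proposition~\ref{P:gluing} applies.
\end{proof}

\begin{lemma}\label{L:hitchin}
If $\chi(\theta)$ is bounded on $\Sigma$, then (2) and (4) of Theorem~\ref{T:bounded} hold.
\end{lemma}
\begin{proof}
For (4) we use Simpson's estimate in its local form \cite[Lem.~2.7]{Sim92}, \cite[Prop.~2.1]{Moc16}: for a harmonic bundle of rank $n$ on the unit disc, if the eigenvalues of $\theta(\partial_z)$ are bounded by $r$, then
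\begin{equation}\label{E:simpson}
|\theta|_h\le C_n(1+r)\qquad\text{on the disc of radius }\tfrac12.
\end{equation}
In the coordinates $(\xi,z)$ there is a holomorphic disc of a fixed radius through every point of $X_t$ in every direction. So $|\theta|_h$ is bounded. The logarithmic derivative of $h$ in a flat frame is a constant multiple of $\theta+\theta^\dagger$, and (4) follows.

For (2), choose a compactification $\overline M$ of $M_{\Dol}$ that is projective over $S$. Let $Z\subset\overline M\times_S\cA$ be the closure of the graph of $\chi$ on the locus of Higgs bundles with vanishing rational Chern classes on smooth fibers. Since $Z$ is proper over $\cA$, it suffices to show that $Z\subset M_{\Dol}\times_S\cA$.

A point of $Z$ is a specialization from the graph along a discrete valuation ring $A$. After extending $A$, the generic point is represented by a semistable Higgs bundle whose characteristic polynomial is regular on $X_A$. Let $\cE$ be any coherent lattice in it. By the Cayley--Hamilton theorem, $\Sym(\cT)\cdot\cE$ is again coherent, and it is $\theta$-stable. Now apply Lemma~\ref{L:langton}.
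\end{proof}

\subsection{Harmonic maps on degenerating curves}

Throughout this subsection the fibers of $f$ are curves. Near each node, choose coordinates with $xy=\kappa t$ for a constant $\kappa$, such that the region $|x|,|y|\le1$ is defined. Its intersection with $X_t$ is a \emph{neck} $[0,\Lambda]\times\bR/2\pi\bZ$, with coordinates given by $x=e^{-\sigma+\ii\vartheta}$, and with $\Lambda=\log|\kappa t|^{-1}$. We take the same $\kappa$ at all nodes. Any two metrics on $\cT$ are comparable, so we may assume that ours is $d\sigma^2+d\vartheta^2$ on the necks. The closure of the complement of the necks is the \emph{thick part}. It forms a smooth family of compact surfaces with boundary for $t$ near $0$.

A metric on a local system is an equivariant map $u$ from the universal cover of $X_t$ to the nonpositively curved space $Y=\GL_n(\bC)/U(n)$. The harmonic metric minimizes the energy $\int|du|^2$, and it also does so on any subsurface for its own boundary values. Its energy density is a constant multiple of $|\theta|_h^2$.

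\begin{prop}\label{P:curves}
If every member of $\Sigma$ has a $C$-Lipschitz metric, then $\chi(\theta)$ is bounded on $\Sigma$.
\end{prop}
\begin{proof}
Let $u$ be the harmonic metric, put $a_k=\tr\theta^k$, and let
\[
r=\max_{1\le k\le n}\ \sup_{X_t}|a_k|^{1/k}.
\]
We have $|a_k|^{2/k}\le C|du|^2$. A positive power of the absolute value of a holomorphic function is subharmonic, so
\begin{equation}\label{E:mean_value}
|a_k(p)|^{2/k}\le C\int_{B(p,1)}|du|^2\qquad\text{for all }p\in X_t.
\end{equation}
Comparison with the Lipschitz metric bounds the total energy of $u$ by a constant times the area. This proves the result for $t$ away from $0$. For small $t$ it gives
\begin{equation}\label{E:energy}
\int_{X_t}|du|^2\le C\Lambda\qquad\text{and}\qquad r^2\le C\Lambda.
\end{equation}
We may therefore assume that $1\le r<\Lambda/2$. By the maximum principle on the necks, $r$ is attained at a point $p$ of some component $Z$ of the thick part. Let $Z^+$ be the union of $Z$ with a collar of length $r$ in each adjacent neck. We will show that the energy of $u$ on $Z^+$ is at most $Cr$. Then \eqref{E:mean_value} gives $r^2\le Cr$, which finishes the proof.

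\medskip
\textbf{Step 1.} We estimate $du$ on the necks. Write $a_k=\phi_k(x)(dx/x)^k$, and let $\phi_k^0$ be the constant term of the Laurent series of $\phi_k$. Each circle $\{\sigma=\text{const}\}$ contains a point where $|\phi_k|\geq|\phi_k^0|$. Summing \eqref{E:mean_value} along the neck and using \eqref{E:energy}, we get $|\phi_k^0|\le C$. Cauchy's estimates give
\[
|\phi_k-\phi_k^0|\le Cr^k\big(e^{-\sigma}+e^{-(\Lambda-\sigma)}\big).
\]
Measure $\sigma$ from the end that meets $Z$. By \eqref{E:simpson},
\begin{equation}\label{E:neck}
|du|\le Cr\ \text{ on }Z,\qquad|du|\le C(1+re^{-\sigma/n})\ \text{ for }0\le\sigma\le r.
\end{equation}
In particular $|du|\le C$ on the boundary of $Z^+$.

\medskip
\textbf{Step 2.} We find a metric on $Z$ with bounded derivative that is not too far from $u$. Choose a finite generating set of $\pi_1(Z,p)$, closed under inverses and represented by loops of bounded length, and let $\rho$ be the monodromy. For the metric $h=u(p)$, the generators have norm at most $e^{Cr}$ by \eqref{E:neck}. For the Lipschitz metric they have bounded norm, so every conjugation invariant polynomial in the generators is bounded.

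By a theorem of Procesi \cite[Thm.~3.4]{Pro76}, there is an $m$ such that every word in generic $n\times n$ matrices is a linear combination of words of length at most $m$, with invariant polynomials as coefficients. Define
\[
\|v\|^2_{h'}=\sum_{|w|\le m}\|\rho(w)v\|_h^2,
\]
where $w$ runs over words in the generators. Applying the theorem to words of length $m+1$ shows that the generators have bounded norm for $h'$. Moreover $h\le h'\le e^{Cr}h$. With a fixed partition of unity on $Z$, we can therefore construct an equivariant map $u_1$ over $Z$ such that $|du_1|\le C$ and $u_1(p)$ is at bounded distance from $h'$. The distance between $u_1$ and $u$ is then at most $Cr$ everywhere on $Z$.

\medskip
\textbf{Step 3.} On each collar, join $u_1(0,\vartheta)$ to $u(r,\vartheta)$ by a geodesic parameterized by $\sigma\in[0,r]$. By Step 2 and \eqref{E:neck} its length is at most $Cr$, so the $\sigma$-derivative is bounded. The $\vartheta$-derivative is bounded at both ends, and hence everywhere, because the norm of a Jacobi field in $Y$ is convex.

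We have extended $u_1$ to an equivariant map over $Z^+$ with bounded derivative and with the same boundary values as $u$. Its energy is at most $Cr$, so the same holds for $u$.
\end{proof}

A harmonic bundle on the complement of a normal crossings divisor is \emph{tame} if the characteristic polynomial of $\theta$ has logarithmic poles. It is \emph{pure imaginary} if in addition the residues of $\theta$ have purely imaginary eigenvalues. We use the following theorem of Jost--Zuo and Mochizuki \cite{JZ97}, \cite[Part~5]{Moc07}: a local system on a smooth quasi-projective variety has a tame pure imaginary pluriharmonic metric if and only if it is semisimple, and this metric is unique up to a flat automorphism. The energy comparison in the next proof follows the method of \cite{Wol91,JZ97}.

\begin{prop}\label{P:limit_curves}
Theorem~\ref{T:limit} holds when the fibers of $f$ are curves.
\end{prop}
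\begin{proof}
We build a test metric. On the thick part $\bL$ is independent of $\tau$, and we use a fixed metric there. On a neck, in a flat frame over $\widetilde V$, the equivariance condition reads $u(\sigma,\vartheta+2\pi)=M\cdot u(\sigma,\vartheta)$ for a fixed matrix $M$. Write $M=e^{2\pi(A+J)}$, with $A$ semisimple, $J$ nilpotent and $[A,J]=0$. Choose a semisimple $H$ with integer eigenvalues such that $[H,A]=0$ and $[H,J]=2J$. Let $y_0\in Y$ be a metric for which the joint eigenspaces of $A$ and $H$ are orthogonal. Put
\[
u_0(\sigma,\vartheta)=e^{\vartheta(A+J)}(1+\sigma')^{H/2}\cdot y_0,\qquad\sigma'=\min(\sigma,\Lambda-\sigma).
\]
Conjugation by $(1+\sigma')^{-H/2}$ takes $A+J$ to $A+J/(1+\sigma')$. The Hermitian parts of $A$ and $J$ at $y_0$ are orthogonal. So if $\delta=\inf_{y}\dist_Y(y,My)$ is the translation length of $M$, which equals the displacement of $y_0$ by $e^{2\pi A}$, then
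\[
|du_0|^2=(\delta/2\pi)^2+O\big((1+\sigma')^{-2}\big).
\]
Since $\re\tau$ is bounded, we can interpolate between $u_0$ and the fixed metric over collars of length $1$, with bounded derivative. The resulting metrics are uniformly Lipschitz, and their energy is $\sum\Lambda\delta^2/2\pi+O(1)$, where the sum is over the necks.

Let $u$ be the harmonic metric. By Proposition~\ref{P:curves} and \eqref{E:simpson}, both $\chi(\theta_\tau)$ and $|du|$ are bounded. On every circle of a neck we have $\int|\partial_\vartheta u|^2d\vartheta\ge\delta^2/2\pi$. Comparing energies gives
\begin{equation}\label{E:radial}
\int_{\text{necks}}|\partial_\sigma u|^2\le C.
\end{equation}

Take a sequence with $\im\tau\to\infty$, and choose flat frames that are orthonormal at a base point near $D_i^\circ$. By the gradient bound and elliptic regularity, a subsequence converges on compact sets to a harmonic bundle on $D_i^\circ$. Its monodromy lies in the closure of the conjugacy class of that of $\bL_i$. It is tame, because its Higgs field is bounded in the cylindrical metric.

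Near a puncture write this Higgs field as $\Theta\,dx/x$. The norm of $\Theta+\Theta^\dagger$ is a constant multiple of $|\partial_\sigma u|$, so by \eqref{E:radial} it tends to zero along some sequence of points approaching the puncture. Hence the eigenvalues of the residue are purely imaginary. By the theorem recalled above, the limit is semisimple, so it is the semisimplification of $\bL_i$, and its Higgs field is $\theta_i$. Thus the bounded family $\chi(\theta_\tau)$ has only one limit point, and it is the stated one.
\end{proof}

\subsection{The proofs of Theorems~\ref{T:bounded} and~\ref{T:limit}}

The passage to higher dimensions uses linear sections. Embed $X$ in a projective space over $S$, and let $X'\subset X$ be a general linear section of relative dimension one. It is transverse to the strata of $X_0$, so after shrinking $S$ it is again a semistable degeneration. Let $\cA'$ be the corresponding bundle on $S$. Pullback of forms gives a map $\cA\to\cA'$.

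\begin{lemma}\label{L:sections}
There are finitely many such sections $X'_1,\dots,X'_m$ for which $\cA\to\bigoplus\cA_j'$ is the inclusion of a subbundle near $0$.
\end{lemma}
\begin{proof}
The tangent lines to general linear sections are dense in the projectivized tangent bundle of each $D_i^\circ$. So a nonzero section of $\Sym^k\Omega$ over $X_0$ has nonzero pullback to a general $X'_0$. The fiber of $\cA$ at $0$ is finite dimensional, so finitely many sections make the map injective on that fiber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bounded}]
Conditions (1) and (3) are equivalent by Lemmas~\ref{L:compact} and~\ref{L:lipschitz}. By Lemmas~\ref{L:compact} and~\ref{L:hitchin}, condition (2) is equivalent to the boundedness of $\chi(\theta)$, and this implies (4) and hence (3). It remains to bound $\chi(\theta)$ assuming (3).

For $t$ away from $0$, this follows from (1), since the nonabelian Hodge correspondence is a homeomorphism in smooth families \cite[\S7]{Sim94b}. Near $0$, restrict to the sections $X'_j$. The logarithmic tangent bundle of $X'_j$ maps to $\cT$, so uniformly Lipschitz metrics restrict to uniformly Lipschitz metrics. The harmonic metric is pluriharmonic, so it restricts to a harmonic metric, whose Higgs field is the pullback of $\theta$. Proposition~\ref{P:curves} bounds the image of $\chi(\theta)$ in each $\cA_j'$, and Lemma~\ref{L:sections} then bounds $\chi(\theta)$.
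\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:limit}]
By Proposition~\ref{P:limit_curves}, the image of $\chi(\theta_\tau)$ converges in each $\cA_j'$. So $\chi(\theta_\tau)$ converges, by Lemma~\ref{L:sections}. For a general section $X'$, the tame pure imaginary harmonic bundle on $D_i^\circ$ restricts to one on $X'\cap D_i^\circ$. The restricted local system is therefore semisimple, and so it is the semisimplification of the restriction of $\bL_i$. By Proposition~\ref{P:limit_curves} again, the limit of $\tr(\theta_\tau^k)$ and the section $\tr(\theta_i^k)$ have the same pullback to every general $X'\cap D_i^\circ$. Hence they are equal.
\end{proof}

\end{document}
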